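\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{remark}{Remark}
\theoremstyle{definition}\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb R}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title{Finite total curvature and a half-space theorem for nonorientable stable minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a complete nonorientable stable minimal surface with compact boundary in $\rr^3$ has finite total curvature, as conjectured by Ros. When the boundary is not compact, we show that the surface is $\delta$-parabolic, and we deduce a half-space theorem in which it need not be proper or embedded.
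\end{abstract}

\section{Introduction}

One of the starting points of the global theory of minimal surfaces is that the only complete orientable stable minimal surfaces in $\rr^3$ are the planes \cite{CP,FS,Po}. Fischer-Colbrie \cite{FC} showed that stability outside a compact set already forces finite total curvature. Gulliver and Lawson \cite{GL}, and later Meeks \cite{Mk}, described stable surfaces near an isolated singularity. Stable surfaces are also the barriers behind the strong half-space theorem of Hoffman and Meeks \cite{HM} and the maximum principle at infinity of Meeks and Rosenberg \cite{MR}.

Less is known about nonorientable surfaces. For them, stability involves only the odd functions on the orientable double cover. It does not pass to coverings and it provides no positive Jacobi function, so the classical arguments are not available.

Ros \cite{R} found a substitute by using harmonic $1$-forms as test functions (see also Palmer \cite{Pa}). He proved that no complete nonorientable minimal surface without boundary in $\rr^3$ is stable, derived curvature estimates, and studied surfaces of finite index without boundary. He conjectured that \textit{a complete nonorientable stable minimal surface in $\rr^3$ with compact boundary has finite total curvature}; see the list of open problems in \cite{MP}. For embedded surfaces this follows from his estimates and the quadratic curvature decay theorem of Meeks, P\'erez and Ros \cite{MPR}. To our knowledge, the general case has remained open.

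If the boundary is not compact, the natural question concerns the conformal type. Meeks and Rosenberg \cite{MR} proved that complete surfaces with boundary and nonnegative curvature are $\delta$-parabolic, and conjectured the same for stable minimal surfaces (see \cite{MP}). Neel \cite{N} proved that minimal graphs with boundary are parabolic. Parabolicity leads to half-space theorems, most directly through a recent inequality of Colding and Minicozzi \cite{CM}.

In this paper, we prove the conjecture of Ros and the nonorientable case of the conjecture of Meeks and Rosenberg.

\begin{theorem}\label{t1}
A complete nonorientable stable minimal surface immersed in $\rr^3$ with compact boundary has finite total curvature.
\end{theorem}

\begin{theorem}\label{t2}
Let $M$ be a complete nonorientable stable minimal surface immersed in $\rr^3$ with nonempty boundary. Then $M$ is $\delta$-parabolic. Moreover, if $S$ is a properly immersed minimal surface without boundary and disjoint from $M$, then $\dist(M,S)=\dist(\partial M,S)$.
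\end{theorem}

Our proof of Theorem \ref{t1} also covers quotients of $\rr^3$ by translations and surfaces with an isolated singularity (Theorem \ref{main}).

Let us point out why the argument of Ros does not apply in the presence of a boundary. The second variation of his test functions is exactly zero. Cutting them off near the boundary makes it positive, and this error cannot be removed by imposing finitely many linear conditions. We show instead that the error controls the whole harmonic form, by means of a flux formula. The general scheme resembles that of Menezes' half-space theorem for ideal Scherk graphs \cite{Me}, which builds on Rosenberg, Schulze and Spruck \cite{RSS}: solve a Dirichlet problem on each domain of an exhaustion, pass to the limit, and use flux to show that the limit is rigid.

\section{Preliminaries}

In this section, we fix the notation, prove the flux formula, and state the results that we quote. Surfaces are connected, and their boundary is smooth and possibly empty. Complete means complete as a metric space.

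Let $\Lambda$ be a discrete, possibly trivial, group of translations, and let $M$ be a nonorientable minimal surface immersed in $\rr^3/\Lambda$. Denote by $\Sigma$ its orientable double cover, by $\tau$ the deck involution, and by $N$ the unit normal of $\Sigma$. The involution $\tau$ is an antiholomorphic isometry and $N\circ\tau=-N$. A function or a form on $\Sigma$ is \textit{even} or \textit{odd} according to whether $\tau^*$ preserves it or changes its sign.

We write $A=-dN$ for the shape operator, $J=N\times$ for the complex structure, and $K$ for the Gauss curvature. Then
$$AJ=-JA,\qquad A^2=-K\,\mathrm{Id},\qquad |A|^2=-2K.$$
Since $N$ is not constant, the set $Z$ of interior zeros of $K$ is discrete. The Jacobi operator is $L=\Delta+|A|^2$, and $LN=0$.

\begin{definition}
The surface $M$ is \textit{stable} in a $\tau$-invariant open set $O\subset\Sigma\setminus\partial\Sigma$ if
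$$Q(f)=\int_\Sigma|\nabla f|^2-|A|^2f^2\geq0$$
for every odd Lipschitz function $f$ with compact support in $O$. It is stable if this holds for $O=\Sigma\setminus\partial\Sigma$.
\end{definition}

We extend $Q$ and its bilinear form to $\rr^3$-valued maps by summing over the coordinates.

\begin{definition}
A surface immersed in $\rr^3\setminus\{0\}$ is \textit{complete outside the origin} if every divergent path of finite length tends to $0$.
\end{definition}

\begin{definition}
Let $M$ be complete with nonempty boundary, and let $d$ be the intrinsic distance to $\partial M$. We say that $M$ is \textit{$\delta$-parabolic} if, for every $\delta>0$, bounded harmonic functions on $\{d\geq\delta\}$ are determined by their boundary values.
\end{definition}

Let $Y$ be the vector field dual to a real harmonic $1$-form on an open subset of $\Sigma$. We regard $Y$ as a map into $\rr^3$, and this map is odd if the form is odd. The endomorphism $\nabla Y$ is symmetric and trace-free, and $dY(e)=\nabla_eY+\langle Ae,Y\rangle N$. Differentiating again, and using the Codazzi equation and the Bochner formula $\tr\nabla^2Y=KY$, we get $\Delta Y=KY-A^2Y+2\tr(A\nabla Y)N$. This is the identity of Ros \cite{R}:
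\begin{equation}\label{ros}
LY=2uN,\qquad\mbox{where } u=\tr(A\nabla Y).
\end{equation}

Away from $Z$, the endomorphisms $A$ and $JA$ form an orthogonal basis of the symmetric trace-free ones. Hence we can write
$$\nabla Y=aA+bJA,\qquad a=u/|A|^2,$$
and we set $P=N\times Y-bN$. For an arc $\gamma$ with unit tangent $T$ and conormal $\nu=-JT$, define the flux of $a$ across $\gamma$ by
$$F_a(\gamma)=\int_\gamma\Big(\frac{\partial a}{\partial\nu}\,N-a\,\frac{\partial N}{\partial\nu}\Big)ds.$$
The following result is a form of the classical relation between Jacobi functions and branched minimal surfaces with a given Gauss map (compare \cite{MoR,R}).

\begin{theorem}[Flux Theorem]\label{flux}
Away from $Z$, the following hold.
\begin{enumerate}
\item $Y=P\times N$.
\item $La=0$.
\item If $\gamma$ goes from $p$ to $q$, then $P(q)-P(p)=F_a(\gamma)$.
\end{enumerate}
\end{theorem}

\begin{proof}
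The first item is immediate. The tangent part of $dP(e)$ is $J\nabla_eY+bAe=aJAe$. Thus $dP=\xi N+aJA$ for some real $1$-form $\xi$.

Let $e_1,e_2=Je_1$ be an orthonormal frame, and write $a_i=da(e_i)$ and $\xi_i=\xi(e_i)$. We have $JAe_1=-Ae_2$ and $JAe_2=Ae_1$. Since $JA=-N\times dN$, we also have $d(JA)(e_1,e_2)=|A|^2N$. Therefore
$$0=d(dP)(e_1,e_2)=(a_1-\xi_2)Ae_1+(a_2+\xi_1)Ae_2+\big(d\xi(e_1,e_2)+|A|^2a\big)N.$$
As $A$ is invertible, $\xi=*da$, and then $La=0$. Finally, $\xi(T)=\partial a/\partial\nu$ and $JAT=A\nu=-\partial N/\partial\nu$, which gives the third item.
\end{proof}

We will construct holomorphic forms with H\"ormander's weighted method \cite{Ho}. Let $X$ be a Riemann surface. For a complex $1$-form $\beta$, denote by $\beta'$ and $\beta''$ its parts of type $(1,0)$ and $(0,1)$, and by $\|\beta\|$ its $L^2$ norm, which is conformally invariant. Set
$$I(\beta)=i\int_X\beta\wedge\bar\beta=\|\beta'\|^2-\|\beta''\|^2.$$

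Let $\varphi$ be a locally Lipschitz subharmonic function on $X$. We denote by $\mathcal H_\varphi$ the space of holomorphic $1$-forms $\omega$ with $\|e^{-\varphi/2}\omega\|<\infty$. Consider the unitary connection
$$d_\varphi=d+\tfrac12(\bar\partial\varphi-\partial\varphi)$$
on the trivial line bundle. It is flat where $\varphi$ is harmonic. For a Lipschitz function $f$ with compact support, we expand the squares and use $I(df)=0$ to get
\begin{equation}\label{bk}
I(d_\varphi f)=-\frac12\int_X\langle\nabla\varphi,\nabla|f|^2\rangle=\frac12\int_X|f|^2\Delta\varphi\geq0,
\end{equation}
where $\Delta\varphi$ is understood as a measure.

\begin{proposition}\label{proj}
There is a linear map $\beta\mapsto\alpha$ on the square integrable $(1,0)$-forms such that $e^{\varphi/2}\alpha\in\mathcal H_\varphi$ and
$$\|\alpha\|=\inf_f\|\beta-d'_\varphi f\|,\qquad \|\beta-\alpha\|=\sup_{\|d_\varphi'f\|\leq1}|(\beta,d'_\varphi f)|,$$
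where $f$ runs over the Lipschitz functions with compact support.
\end{proposition}

\begin{proof}
Take an exhaustion $X_1\subset X_2\subset\cdots$ of $X$ by relatively compact domains. Solve the Dirichlet problem on $X_n$ in variational form: let $\alpha_n$ be the element of least norm in the closure of $\{\beta-d'_\varphi f:\supp f\subset X_n\}$. The forms $\alpha_n$ converge in $L^2$ to the orthogonal projection $\alpha$ of $\beta$ onto the orthogonal complement of all the forms $d'_\varphi f$. This gives the two formulas. Since $d'_\varphi(e^{\varphi/2}g)=e^{\varphi/2}\partial g$, the form $e^{\varphi/2}\alpha$ is orthogonal to $\partial g$ for every test function $g$. By Weyl's lemma, it is holomorphic.
\end{proof}

We end this section with two known results.

\begin{theorem}[B\'erard and Castillon \cite{BC}]\label{bc}
Let $X$ be a complete noncompact Riemannian surface without boundary, with curvature $K_X$. Let $W$ be a locally integrable function whose positive part is integrable. If $\int|\nabla f|^2+(K_X+W)f^2\geq0$ for all $f\in C_0^\infty(X)$, then $W$ is integrable and $X$ is conformally a closed surface minus finitely many points.
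\end{theorem}

\begin{theorem}[Colding and Minicozzi {\cite[Corollary 0.5]{CM}}]\label{cm}
Let $S$ be a properly immersed minimal surface without boundary in $\rr^3$. On any minimal surface disjoint from $S$, the function $\sqrt{\dist(\cdot,S)}$ is superharmonic.
\end{theorem}

\section{Main Results}

We now state the general form of Theorem \ref{t1}.

\begin{theorem}\label{main}
Let $M$ be a nonorientable immersed minimal surface with compact boundary that is stable outside a compact set. Suppose that either
\begin{enumerate}
\item[(a)] $M$ is complete in $\rr^3/\Lambda$, or
\item[(b)] $M$ lies in $\rr^3\setminus\{0\}$ and is complete outside the origin.
\end{enumerate}
Then $M$ has finite total curvature and is conformally a compact surface, possibly with boundary, minus finitely many interior points.
\end{theorem}

The idea is the following. Stability shows that the Jacobi function $a$ associated with a harmonic form is no larger than the error made by cutting off the form. By the Flux Theorem, $P$ is then almost constant, so the form is controlled by its size near the boundary. On the other hand, if the genus is infinite, or if $M$ is not $\delta$-parabolic, the limits given by Proposition \ref{proj} violate this control.

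We begin with the estimate. Suppose that $M$ is stable in $O$, and let $U\subset O$ be open and $\tau$-invariant. Let $\eta_j$ be even Lipschitz functions with compact support in $O$, such that on each compact subset of $U$ we have $\eta_j=1$ for large $j$. For a holomorphic $1$-form $\omega$ on $O$, set
$$E(\omega)=\limsup_{j\to\infty}\Big(\int_\Sigma|\nabla\eta_j|^2|\omega|^2\Big)^{1/2}.$$

\begin{claim}\label{c1}
Let $\Gamma\subset U\setminus Z$ be compact and connected, and let $B\subset O$ be a $\tau$-invariant open set that meets $\Gamma$. There is a constant $c$, independent of $\omega$, such that
$$\sup_\Gamma|\omega|\leq c\,\big(E(\omega)+\|\omega\|_{L^2(B)}\big).$$
\end{claim}

\begin{proof}
The form $\sigma\omega=\overline{\tau^*\omega}$ is holomorphic, and we can write $\omega=\omega_1+i\omega_2$ with
$$\omega_1=\frac{\omega-\sigma\omega}{2},\qquad\omega_2=\frac{\omega+\sigma\omega}{2i}.$$
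We have $\sigma\omega_k=-\omega_k$, so $\re\omega_k$ is odd. Since $\eta_j$ and $B$ are invariant under $\tau$, the right-hand side of the estimate is no larger for $\omega_k$ than for $\omega$. Hence we can assume that $\re\omega$ is odd and that $E(\omega)<\infty$.

Let $Y$ be dual to $\re\omega$. By \eqref{ros}, $u$ is even and $\langle Y,LY\rangle=0$. Integrating by parts,
$$Q(\eta_jY)=\int_\Sigma|\nabla\eta_j|^2|Y|^2.$$
Let $\chi\in C_0^\infty(U)$ be even, so that $\chi N$ is odd. From $LN=0$ and \eqref{ros} we get, for large $j$,
$$Q(\chi N)=\int_\Sigma|\nabla\chi|^2,\qquad Q(\eta_jY,\chi N)=-2\int_\Sigma\chi u.$$
The form $Q$ is nonnegative on odd maps with compact support in $O$. Thus the Cauchy--Schwarz inequality gives
\begin{equation}\label{dual}
\Big|\int_\Sigma\chi u\Big|\leq E(\omega)\,\|\nabla\chi\|_{L^2}.
\end{equation}
Since $u$ is even, \eqref{dual} holds for every $\chi\in C_0^\infty(U)$, as we see by replacing $\chi$ with its even part.

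Choose connected open sets $\Gamma\subset V'\Subset V\Subset U\setminus Z$, with $V'$ a finite union of coordinate disks. On $V$, the function $|A|^2$ is smooth and bounded away from zero. So \eqref{dual} gives $\|a\|_{H^{-1}(V)}\leq cE(\omega)$. Since $La=0$, interior elliptic estimates yield
$$\|a\|_{C^1(V')}\leq cE(\omega).$$

Fix $p\in\Gamma\cap B$. Cauchy's estimates bound $Y$ and $\nabla Y$ at $p$, so $|P(p)|\leq c\|\omega\|_{L^2(B)}$. Every $q\in\Gamma$ is joined to $p$ by an arc $\gamma\subset V'$ of uniformly bounded length. By the Flux Theorem,
$$|Y(q)|\leq|P(q)|\leq|P(p)|+|F_a(\gamma)|\leq c\,\big(\|\omega\|_{L^2(B)}+E(\omega)\big).\qedhere$$
\end{proof}

The next two claims produce the forms to which we will apply this estimate.

\begin{claim}\label{c2}
If $X$ is a Riemann surface of infinite genus and $\varphi$ is a subharmonic function of class $C^{1,1}_{\rm loc}$, then $\mathcal H_\varphi$ has infinite dimension.
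\end{claim}

\begin{proof}
Fix $k$, and take disjoint smooth compact subsurfaces $S_1,\dots,S_k\subset X$, each of genus two with one boundary curve. On each $S_l$, replace $\varphi$ by the harmonic function with the same boundary values. The new function is subharmonic and locally Lipschitz. It differs from the old one by a bounded function, so $\mathcal H_\varphi$ does not change.

Now $d_\varphi$ is flat in the interior of $S_l$. Its holonomy along a curve parallel to $\partial S_l$ is trivial, because this curve is a product of commutators. Hence it extends to a flat unitary line bundle on the closed surface obtained by attaching a disk to $S_l$. Give this surface any complex structure compatible with its orientation. By the Riemann--Roch theorem, there is a nonzero holomorphic $1$-form with values in the bundle. This form is closed, and $I$ is positive on it.

The form is exact in a neighborhood of the attached disk. Subtracting an exact form, which does not change $I$, we can make it vanish near that disk. We obtain a form $\beta_l$ with compact support in the interior of $S_l$ such that
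$$d_\varphi\beta_l=0,\qquad I(\beta_l)>0.$$

Let $\beta$ be a nontrivial linear combination of $\beta_1,\dots,\beta_k$. The supports are disjoint, so $I(\beta)>0$. For $f$ Lipschitz with compact support, Stokes' theorem gives $\int d_\varphi f\wedge\bar\beta=\int d(f\bar\beta)=0$. Using \eqref{bk}, we get
$$\|\beta'-d'_\varphi f\|^2\geq I(\beta-d_\varphi f)=I(\beta)+I(d_\varphi f)\geq I(\beta).$$
So the limit $\alpha$ that Proposition \ref{proj} assigns to $\beta'$ is not zero. It follows that $\dim\mathcal H_\varphi\geq k$.
\end{proof}

\begin{claim}\label{c3}
Let $h\geq0$ be a bounded, locally Lipschitz, subharmonic function on a Riemann surface $X$. Suppose that $h$ is harmonic near a point $q$, with $h(q)>0$ and $dh(q)\neq0$. For every neighborhood $D$ of $q$, there are square integrable holomorphic forms $\omega_t$ on $X$ such that
$$\int_{\{h=0\}}|\omega_t|^2\leq1\qquad\mbox{and}\qquad\int_D|\omega_t|^2\to\infty\quad\mbox{as }t\to\infty.$$
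\end{claim}

\begin{proof}
This is the standard construction of peak sections \cite{Ho,T}. Let $h_0=h(q)$. After shrinking $D$, we can choose a holomorphic coordinate $z=x+iy$ such that $D=\{|z|<2r\}$ and $h=h_0+x\geq h_0/2$ on $D$. The function $\varphi=th^2$ is subharmonic on $X$, and on $D$ we have
$$\varphi=2\re\Phi+\frac t2|z|^2,\qquad\Phi=\frac t2\Big(h_0^2+2h_0z+\frac{z^2}2\Big).$$

Take $\chi\in C_0^\infty(D)$ with $0\leq\chi\leq1$ and $\chi=1$ for $|z|\leq r$, and set $\beta=\chi e^{\Phi-\varphi/2}dz$. Then
$$\|\beta\|^2=2\int\chi^2e^{-t|z|^2/2}dx\,dy\sim4\pi/t\qquad\mbox{as }t\to\infty.$$
For $f$ Lipschitz with compact support, an integration by parts gives
$$|(\beta,d'_\varphi f)|=2\Big|\int\chi_{\bar z}\,e^{\Phi-\varphi/2}\bar f\,dx\,dy\Big|\leq c\,e^{-tr^2/4}\Big(\int_D|f|^2dx\,dy\Big)^{1/2}.$$
On the other hand, \eqref{bk} gives $\|d'_\varphi f\|^2\geq t\int_D|f|^2dx\,dy$.

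Thus the limit $\alpha$ in Proposition \ref{proj} satisfies $\|\alpha\|\leq\|\beta\|$ and, for $t\geq1$, $\|\beta-\alpha\|\leq ce^{-tr^2/4}$. In particular, $\|\alpha\|_{L^2(D)}\geq\|\beta\|/2$ for large $t$. Set $\omega_t=e^{\varphi/2}\alpha/\|\beta\|$. This form is square integrable because $\varphi$ is bounded. The integral of $|\omega_t|^2$ is at most $1$ on $\{h=0\}$ and at least $e^{th_0^2/4}/4$ on $D$.
\end{proof}

With these three claims we can prove the theorems.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\rho=1$ in case (a), and let $\rho$ be the Euclidean distance to the origin in case (b). The function $\log\rho$ is subharmonic on every minimal surface. If $g$ denotes the induced metric, then $\hat g=\rho^{-2}g$ is complete. Indeed, in case (b), along a divergent path of finite $\hat g$-length the function $\log\rho$ would be bounded. The path would then have finite length without tending to $0$.

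Attach a disk conformally to each component of $\partial\Sigma$ to obtain a Riemann surface $X$ without boundary. We first prove that $X$ has finite genus. Suppose that it does not. Let $\mathcal V$ be the space of holomorphic $1$-forms $\omega$ on $X$ such that $\rho^{-2}|\omega|^2$ is integrable outside a compact set.

We affirm that $\mathcal V$ has infinite dimension. Choose disjoint closed coordinate disks $\{|z|\leq1\}$, each containing one of the attached disks in its interior. Choose a smooth function $\varphi_0$ on $X$ equal to $2\log\rho$ outside them. Let $\psi=|z|^2-1-\log|z|^2$ on these disks and $\psi=0$ elsewhere. Let $X'$ be $X$ minus the centers of the disks. On $X'$ the function $\psi$ is of class $C^{1,1}_{\rm loc}$, and its Laplacian in the coordinate $z$ is $4$ inside the disks. Hence $\varphi=\varphi_0+m\psi$ is subharmonic on $X'$ for a large integer $m$.

By Claim \ref{c2}, the space $\mathcal H_\varphi$ of $X'$ has infinite dimension. Near each center, $e^{-\varphi}$ is comparable to $|z|^{2m}$, so the elements of $\mathcal H_\varphi$ have poles of order at most $m$ there. Thus $\mathcal V$ has finite codimension in $\mathcal H_\varphi$, and our affirmation follows.

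Now let $O$ be the complement in $\Sigma$ of a nonempty $\tau$-invariant compact set containing $\partial\Sigma$, chosen so that $M$ is stable in $O$. Take an even smooth function $\eta$, with $0\leq\eta\leq1$ and $\supp\eta\subset O$, that equals $1$ outside a compact set. Let $s$ be the lift to $\Sigma$ of the $\hat g$-distance to a point of $M$, and set
\begin{equation}\label{cut}
\eta_j=\eta\,\min\{1,(2-s/j)^+\}.
\end{equation}
These functions have compact support in $O$, and we can use them in Claim \ref{c1} with $U=\Sigma\setminus\supp(1-\eta)$.

Let $C_0\subset X$ be the union of the attached disks with a $\tau$-invariant compact subset of $\Sigma$, chosen so that $\supp(1-\eta)$ lies in the interior of $C_0$. The gradient of the second factor in \eqref{cut} has norm at most $1/(j\rho)$. Therefore
$$E(\omega)\leq\max|\nabla\eta|\,\|\omega\|_{L^2(C_0)}\qquad\mbox{for all }\omega\in\mathcal V.$$

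Choose a smooth compact domain $C_1\subset X$ that contains $C_0$ in its interior and satisfies $\partial C_1\cap Z=\emptyset$. Every component of $U$ meets the interior of $C_0$, because $\Sigma$ is connected. Removing the discrete set $Z$ does not disconnect it. So each of the finitely many curves of $\partial C_1$ can be joined to the interior of $C_0$ by an arc in $U\setminus Z$. Applying Claim \ref{c1} to the union of the curve and the arc, with $B=O\cap\mathrm{int}\,C_0$, we get
$$\sup_{\partial C_1}|\omega|\leq c\,\|\omega\|_{L^2(C_0)}\qquad\mbox{for all }\omega\in\mathcal V.$$

The open Riemann surface $X$ carries a holomorphic $1$-form $\omega_0$ without zeros \cite{GN}. By the maximum principle,
$$\sup_{C_1}|\omega/\omega_0|\leq c\,\sup_{C_0}|\omega/\omega_0|\qquad\mbox{for all }\omega\in\mathcal V.$$
By Montel's theorem, the unit ball of $\mathcal V$ for the norm $\sup_{C_0}|\omega/\omega_0|$ is totally bounded. Hence $\mathcal V$ has finite dimension, which is a contradiction.

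So $\Sigma$ has finite genus. If $M$ contains $k$ disjoint M\"obius bands, then $\Sigma$ has genus at least $k-1$. It follows that $M$ is orientable outside a compact set. Over that region the covering is trivial. Thus, outside a compact subset of $\Sigma$, we have $Q(f)\geq0$ for all test functions $f$, odd or not.

We can assume that $X$ is not compact. Give it a smooth conformal metric that agrees with $\hat g$ outside a compact set, and keep the notation $\hat g$. Outside that set, its curvature and area element satisfy
$$\hat K\,d\hat A=(K+\Delta\log\rho)\,dA\geq K\,dA.$$
Hence, for $f$ supported outside a large compact set,
$$\int\big(|\hat\nabla f|^2+(\hat K+\rho^2K)f^2\big)\,d\hat A\geq Q(f)\geq0.$$

Take smooth functions with $\theta_0^2+\theta_1^2=1$, where $\theta_0$ has compact support and $\theta_1$ is supported outside that large compact set. For every $f\in C_0^\infty(X)$,
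$$|\hat\nabla f|^2=\sum_{i=0}^1\big(|\hat\nabla(\theta_if)|^2-|\hat\nabla\theta_i|^2f^2\big).$$
So the hypothesis of Theorem \ref{bc} holds for $(X,\hat g)$ with
$$W=\theta_1^2\rho^2K-\theta_0^2\hat K+|\hat\nabla\theta_0|^2+|\hat\nabla\theta_1|^2.$$
Outside a compact set, $W\,d\hat A=K\,dA\leq0$. We conclude that $\int_\Sigma|K|\,dA<\infty$ and that $X$ is conformally a closed surface minus finitely many points. The statement for $M$ follows.
\end{proof}

\begin{remark}
Suppose that $M$ is bounded in case (b). Its coordinates are bounded harmonic functions, so they extend across the punctures. Thus $M$ is a compact branched minimal surface minus finitely many points, all of which are mapped to the origin. In other words, isolated singularities of nonorientable stable minimal surfaces in $\rr^3$ are removable.
\end{remark}

\begin{proof}[Proof of Theorem \ref{t2}]
We will prove the following statement:
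\begin{quote}
$(*)$ if $v\geq0$ is bounded, continuous and subharmonic on $M$, and vanishes on $\{d\leq\delta\}$ for some $\delta>0$, then $v\equiv0$.
\end{quote}
This gives $\delta$-parabolicity. Indeed, if a bounded harmonic function on $\{d\geq\delta\}$ has zero boundary values, then $(*)$ applies to its absolute value, extended by zero.

Choose an open set $\Omega$ with smooth boundary such that $\{d\geq\delta\}\subset\Omega\subset\{d>3\delta/4\}$. Let $\Omega_n$ be its intersection with the $n$-th domain of a smooth exhaustion of $M$ whose boundaries are transverse to $\partial\Omega$. Let $h_n$ be the harmonic function on $\Omega_n$ with boundary values $v$. Then $h_n=0$ on $\partial\Omega\cap\partial\Omega_n$. By the maximum principle,
$$v\leq h_n\leq h_{n+1}\leq\sup v\qquad\mbox{on }\Omega_n.$$
The limit $h\geq v$ is bounded and harmonic in $\Omega$. By boundary estimates, it is smooth up to $\partial\Omega$ and vanishes there. Extended by zero, $h$ is locally Lipschitz and subharmonic. It suffices to show that $h\equiv0$.

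Suppose that this is not the case, and lift $h$ and $d$ to $\Sigma$. Every component of $\Omega$ has nonempty boundary, so $h$ is positive and nonconstant on one of them. Hence there is a point $q\notin Z$ over $\Omega$ with $h(q)>0$ and $dh(q)\neq0$. Let $U=\{d>\delta/2\}$, and let $D$ be a small disk around $q$ with $\bar D\subset U\setminus Z$. Let $\omega_t$ be the forms given by Claim \ref{c3} on $X=O=\Sigma\setminus\partial\Sigma$.

Define $\eta_j$ by \eqref{cut}, where now $\eta=\min\{1,(4d/\delta-1)^+\}$ and $s$ is the lift of the intrinsic distance to a point of $M$. Since $M$ is complete, $\eta_j$ has compact support in $O$. Each $\omega_t$ is square integrable and $h=0$ on $\{d\leq3\delta/4\}$. Therefore
$$E(\omega_t)\leq4/\delta\qquad\mbox{and}\qquad\|\omega_t\|_{L^2(B)}\leq1,\quad\mbox{where }B=\{\delta/2<d<3\delta/4\}.$$
The component of $U$ that contains $D$ has boundary points, at which $d=\delta/2$, so it meets $B$. Thus $D$ can be joined to $B$ by an arc in $U\setminus Z$. By Claim \ref{c1}, $\sup_D|\omega_t|$ is bounded independently of $t$. This contradicts Claim \ref{c3} and proves $(*)$.

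Finally, let $S$ be as in the statement and let $w=\dist(\cdot,S)$ on $M$. Suppose that there is a number $c$ with
$$\inf_Mw<c<\inf_{\partial M}w.$$
By Theorem \ref{cm}, the bounded function $v=(\sqrt c-\sqrt w)^+$ is subharmonic. Since $w$ is $1$-Lipschitz, $v$ vanishes where $d\leq\inf_{\partial M}w-c$. But $v$ is not identically zero, which contradicts $(*)$. Hence $\dist(M,S)=\dist(\partial M,S)$.
\end{proof}

\end{document}
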